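\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}

\title{Change of variables and bulk universality\\ for weakly non-Hermitian $\beta$-models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the two-dimensional Coulomb gas at an arbitrary inverse temperature $\beta>0$ in the regime of weak non-Hermiticity, where the $n$ particles stay at distance of order $1/n$ from the real axis. For any confining $C^2$ potential, and at any point where the equilibrium density is positive, we prove that all scaled correlation functions converge uniformly on compact sets. The limit depends only on $\beta$ and on the scaled transverse potential. For $\beta\ne2$ even the existence of the limit in the Gaussian case appears to be new. The energy is not convex, and no solvable model is available for comparison. We show instead that the infinite gas has only one translation invariant Gibbs state with logarithmic charge fluctuations. A change of variables allows two independent samples to exchange blocks of $m$ consecutive particles at an energy cost $o(\log m)$, while the position of the block carries the entropy $\log m$. The same argument excludes zigzag order at every temperature.
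\end{abstract}

\section{Introduction and main results}\label{s:1}

Let $\beta>0$. Our subject is the system of $n$ points $z_j=\lambda_j+i\mu_j\in\C$ with the joint density
\begin{align}\label{p_n}
p_{n,\beta}(z_1,\dots,z_n)=Z_n^{-1}e^{\beta H/2},\qquad
H=\sum_{j\ne k}\log|z_j-z_k|-\sum_{j=1}^n\big(nV(\lambda_j)+W(\lambda_j,n\mu_j)\big).
\end{align}
The potentials satisfy the following conditions.

\medskip
\noindent\textbf{C1.} $V\in C^2(\R)$, and $V(\lambda)\ge(1+\varepsilon_0)\log(1+\lambda^2)$ for some $\varepsilon_0>0$ and all large $|\lambda|$.

\smallskip
\noindent\textbf{C2.} $W\in C^2(\R^2)$, and
\[
\partial_s^2W(\lambda,s)\le C,\qquad |W|+|\partial_\lambda W|+|\partial_\lambda^2W|\le C(1+s^2),\qquad
\lim_{|s|\to\infty}\inf_\lambda\frac{W(\lambda,s)}{|s|}=\infty .
\]

Neither $V$ nor $W$ has to be convex. The term $W$ holds the points in a strip whose width is comparable to their spacing. Formally setting $\mu_j=0$ gives the usual $\beta$-model on the line. For $\beta=2$, $V=\lambda^2/2$ and $W=cs^2$ we get, up to a dilation, the elliptic Ginibre ensemble in the regime of weak non-Hermiticity discovered by Fyodorov, Khoruzhenko and Sommers \cite{FKS:97,FKS:98}.

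On the global scale the strip is invisible, and the points follow the equilibrium measure of $V$. This is the probability measure on $\R$ which maximizes
\[
\mathcal E_V[m]=\iint\log|\lambda-t|\,dm(\lambda)dm(t)-\int V\,dm .
\]
Under C1 it has a compact support $\sigma$ and a continuous density $\rho$, which satisfies
\begin{equation}\label{rho}
\pi^2\rho^2(\lambda)=\Big(\int\frac{V'(\lambda)-V'(t)}{\lambda-t}\rho(t)dt-\frac14V'(\lambda)^2\Big)_+ .
\end{equation}
Put $g(z)=\int\log|z-t|\rho(t)dt$. After a constant is added to $V$, the density $\rho$ is characterized by
\begin{equation}\label{v}
v(\lambda):=2g(\lambda)-V(\lambda)\le0\quad(\lambda\in\R),\qquad v(\lambda)=0\quad(\lambda\in\sigma).
\end{equation}
See \cite[Chapter 11]{PS:11} for these facts. Formula (\ref{rho}) is the boundary value of the variational identity $\big(\int\frac{\rho(t)dt}{t-z}\big)^2+\int\frac{V'(t)\rho(t)dt}{t-z}=0$.

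The universality conjecture says that the statistics on the scale $1/n$ do not depend on $V$. On the line it is by now a theorem for all $\beta$. The limit, the $\mathrm{Sine}_\beta$ process, was constructed from the tridiagonal and CMV matrix models in \cite{VV:09,KS:09}. Universality was proved by Bourgade, Erd\H os and Yau \cite{BEY:14}, who compared the conditional laws of a block of particles. Shcherbina \cite{S:14} proved it at a fixed point of the spectrum by a change of variables which reduces the model to the Gaussian one, and a related transport method was developed in \cite{BFG:15}. More recently $\mathrm{Sine}_\beta$ has been characterized by a variational principle \cite{EHL:21}, by the Dobrushin--Lanford--Ruelle (DLR) equations \cite{DHLM:21,As:26,CL:26}, and by the loop equations \cite{BH:26}.

As far as we know, each of these proofs uses a solvable reference model, or the convexity of the energy of ordered particles, or a closed hierarchy of loop equations. All three are lost as soon as the points leave the axis. For the planar gas with general $\beta$ there are large deviation principles \cite{LS:17}, local laws and overcrowding bounds \cite{AS:21,T:24}, and results on subsequential local limits \cite{Le:24}, but these do not show that the local limit exists. At weak non-Hermiticity, convergence and universality have been obtained for $\beta=2$ in various settings, with the help of determinantal formulas \cite{FKS:98,ACV:18,AB:23,BS:23}. We are not aware of a convergence result for (\ref{p_n}) with $\beta\neq2$, even for quadratic $V$ and $W$. The obstacle is not only technical. At low temperature the points tend to form a zigzag or several parallel rows, and one has to exclude the coexistence of different phases.

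We prove existence and universality of the limit for all $\beta$. Fix $\lambda_0$ with $\rho_0:=\rho(\lambda_0)>0$ and set
\begin{equation}\label{scal}
\zeta_j=x_j+iy_j=n\rho_0(z_j-\lambda_0),\qquad \xi_n=\sum_{j=1}^n\delta_{\zeta_j},\qquad w(y)=\tfrac12W(\lambda_0,y/\rho_0).
\end{equation}
Let $R_n^{(k)}$ be the $k$-point correlation function of $\xi_n$ with respect to the area measure.

\begin{theorem}\label{t:1}
Let $\beta>0$, let $V$ and $W$ satisfy C1 and C2, and let $\rho(\lambda_0)>0$. Then $\xi_n$ converges in distribution to a point process whose law $\PP_{\beta,w}$ depends only on $\beta$ and $w$. For every $k\ge1$,
\[
\lim_{n\to\infty}R_n^{(k)}(\zeta_1,\dots,\zeta_k)=R^{(k)}_{\beta,w}(\zeta_1,\dots,\zeta_k)
\]
uniformly on compact subsets of $\C^k$, where $R^{(k)}_{\beta,w}$ is the correlation function of $\PP_{\beta,w}$.
\end{theorem}

The limit has an intrinsic description. Consider configurations $\xi=\{\zeta_j=x_j+iy_j\}_{j\in\mathbb Z}$, labelled so that $\dots<x_0\le0<x_1<\dots$, and define the discrepancy
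\begin{equation}\label{D}
D(x)=j-x,\qquad x_j\le x<x_{j+1}.
\end{equation}
For $x>0$ this is the number of real parts in $(0,x]$ minus $x$. We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable. A law $\PP$ on such configurations will be called a \emph{regular Gibbs state} for $(\beta,w)$ if it has three properties.

\medskip
\noindent\textbf{G1.} $\PP$ is invariant under real translations, and its correlation functions satisfy $R^{(k)}\le C_ke^{-|y_1|-\dots-|y_k|}$ for all $k$.

\smallskip
\noindent\textbf{G2.} For every $p<\infty$ we have $\|D(x)\|_p\le C_p\log(2+|x|)$. The spectral measure $\mathsf s$ of the real parts, defined by $\mathrm{Var}\sum_j\varphi(x_j)=\int|\hat\varphi|^2d\mathsf s$, satisfies $\mathsf s([-k,k])\le Ck^2$ for $0<k\le1$.

\smallskip
\noindent\textbf{G3.} Let $1\le a<b$. Given the points with labels outside $(a,b)$, the points with labels in $(a,b)$ have a density on $\{x_a<x_{a+1}<\dots<x_b\}$ proportional to $e^{-\beta\cH_{a,b}}$, where
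\begin{align}\label{H_ab}
\cH_{a,b}&=-\sum_{a<j<k<b}\log|\zeta_j-\zeta_k|+\sum_{a<j<b}\big(w(y_j)+U(\zeta_j)\big),\\
U(\zeta)&=-\lim_{M\to\infty}\sum_{k\notin(a,b),\ |x_k|\le M}\log\frac{|\zeta-\zeta_k|}{\max(1,|x_k|)}.\notag
\end{align}

By G1, G2 and the Borel--Cantelli lemma, for every $\epsilon>0$ we have almost surely
\begin{equation}\label{as}
|D(x)|\le C(\xi)(1+|x|)^\epsilon,\qquad |y_j|\le C(\xi)(1+|x_j|)^\epsilon .
\end{equation}
Hence the limit defining $U$ exists.

Put $\widetilde\PP=(x_1-x_0)^{-1}\PP$. By Palm theory \cite[Chapter 13]{DVJ}, this is a probability measure under which the sequence of gaps and heights
\[
\omega_j=\big(\log(x_{j+1}-x_j),\,y_j\big),\qquad j\in\mathbb Z,
\]
is stationary. The law of this sequence determines $\PP$.

\begin{theorem}\label{t:2}
For every $\beta>0$ and every continuous $w$ there is at most one regular Gibbs state. If $\PP$ is such a state, then the sequence $(\omega_j)$ is weakly mixing under $\widetilde\PP$.
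\end{theorem}

The law $\PP_{\beta,w}$ of Theorem \ref{t:1} is this state.

The proof of Theorem \ref{t:2} starts from the idea of \cite{S:14} that a change of variables should match two equilibrium densities. We apply it to the random potentials which two independent infinite configurations create on a block of $m$ consecutive particles, and then exchange the two blocks. The logarithmic interaction of the real parts changes only by $O(1)$. The heights produce two terms which could be of order $\log m$. The first is a stress term, and it is $o(\log m)$ by the ergodic theorem and the sharp bound in G2. The second is a dipole term, and its leading part has a favourable sign.

If the two configurations belonged to different phases, the position of the block could be read off from the result of the exchange. We would obtain about $m$ essentially disjoint events, each of probability at least of order $m^{-1/2}$, which is impossible. This last step is a form of Landau's energy--entropy argument, for which see Simon and Sokal \cite{SS:81}. Exchanges between two independent samples were used for convex gradient models by Sheffield \cite{Sh:05}.

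\medskip
\textbf{Remarks.}

(i) Theorem \ref{t:1} needs no assumption on the number of intervals in $\sigma$ or on the behaviour of $\rho$ at its zeros, and there is no averaging in $\lambda_0$.

(ii) For $\beta=2$ and $w=y^2/(2\alpha^2)$, the Gaussian computation of \cite{FKS:98} identifies $\PP_{2,w}$ as the determinantal process with the kernel
\[
\frac{e^{-(y_1^2+y_2^2)/(2\alpha^2)}}{\alpha\sqrt\pi}\int_{-\pi}^{\pi}e^{-\alpha^2k^2+ik(\zeta_1-\overline{\zeta_2})}\frac{dk}{2\pi}.
\]
The processes $\PP_{\beta,w}$ thus extend this family as $\mathrm{Sine}_\beta$ extends the sine process.

(iii) If $w$ is even, then by uniqueness the limit is symmetric under $y\to-y$, even for a deep double well. Weak mixing gives $r^{-1}\sum_{j=1}^re^{ij\theta}y_j\to0$ almost surely for every $\theta\notin2\pi\mathbb Z$. In particular, there is no long range zigzag order at any temperature.

(iv) These conclusions do not follow from the one-dimensional geometry alone. The heights interact through a potential decaying like $x^{-2}$, and an interaction with this decay and the opposite sign produces a phase transition in the Ising chain \cite{FS:82}. Also, the Coulomb gas on a cylinder breaks the translation symmetry \cite{AJJ:10}.

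(v) We obtain no rate of convergence, and we do not study the limits in which the scaled width of the strip tends to zero or to infinity.

\medskip
Section \ref{s:2} derives Theorem \ref{t:1} from Theorem \ref{t:2} and Lemmas \ref{l:1}--\ref{l:3}. These lemmas are proved in Section \ref{s:3}, and Theorem \ref{t:2} in Section \ref{s:4}.

\section{Proof of Theorem \ref{t:1}}\label{s:2}

We always assume that $n$ is large. In the variables (\ref{scal}) the density is proportional to $e^{-\beta\cH_n}$, where
\[
\cH_n=-\sum_{j<k}\log|\zeta_j-\zeta_k|+\sum_jq_n(\zeta_j),\qquad
q_n(x+iy)=\tfrac12\big(nV(\lambda)+W(\lambda,y/\rho_0)\big),
\]
and $\lambda=\lambda_0+x/(n\rho_0)$. Uniformly on compact sets,
\begin{equation}\label{q_n}
q_n(x+iy)=\tfrac n2V(\lambda_0)+hx+w(y)+o(1),\qquad h:=V'(\lambda_0)/(2\rho_0).
\end{equation}

\subsection{A priori bounds}

\begin{lemma}\label{l:1}
For every $k$ there is $C_k$, independent of $n$, such that on all of $\C^k$
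\begin{equation}\label{R_b}
R_n^{(k)}(\zeta_1,\dots,\zeta_k)\le C_k\prod_{j=1}^k\exp\{-|y_j|+\beta nv(\lambda_j)/2\}.
\end{equation}
\end{lemma}

Choose $L\ge1$ so that $v(\lambda)\le-c\log(1+\lambda^2)$ for $|\lambda|\ge L$. By (\ref{R_b}), with probability tending to one
\begin{equation}\label{box}
|\lambda_j|\le L,\qquad|\mu_j|\le n^{-1/2},\qquad j=1,\dots,n.
\end{equation}
We can modify $V$ outside $[-L,L]$ so that $V''$ becomes bounded and the bound on $v$ remains valid. This changes neither $\rho$ nor the law conditioned on (\ref{box}). Hence, in proving convergence in distribution, we assume that $V''$ is bounded.

The difference between the planar gas and the gas on the line is measured by
\begin{equation}\label{T}
\tau_{jk}=\frac{(y_j-y_k)^2}{|\zeta_j-\zeta_k|^2}\le\frac{1+(y_j-y_k)^2}{1+(x_j-x_k)^2},\qquad T_j=\sum_{k\ne j}\tau_{jk}.
\end{equation}
Let $\mathcal M_l=\sum_{x_j\in[l,l+1)}(1+y_j^2)$. Expanding the moments in correlation functions, we get $\|\mathcal M_l\|_p\le C_p$ from (\ref{R_b}). The sum of the $T_j$ over $x_j\in[l,l+1)$ is at most $C\sum_{l'}\mathcal M_l\mathcal M_{l'}/(1+|l-l'|^2)$. Therefore, uniformly in $l$ and $n$,
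\begin{equation}\label{mom}
\Big\|\sum_{x_j\in[l,l+1)}(1+y_j^2+T_j)\Big\|_p\le C_p .
\end{equation}
The same bound holds for every process satisfying G1.

\begin{lemma}\label{l:2}
Let $S_n(z)=h+\sum_j(x_j-z)^{-1}$. For every $p<\infty$ and $\Im z\ge1$,
\begin{equation}\label{loc}
\|S_n(z)-i\pi\|_p\le\frac{C_p}{\Im z}+o(1),\qquad n\to\infty,
\end{equation}
where $C_p$ does not depend on $z$, and $o(1)$ is uniform for bounded $z$.
\end{lemma}

By (\ref{R_b}) the $\xi_n$ are tight as locally finite measures on $\R\times[-\infty,\infty]$, and every limit point satisfies the bounds on the correlation functions in G1. In particular, its points are finite and their real parts are distinct.

\begin{lemma}\label{l:3}
Every limit point of $\xi_n$ is invariant under real translations.
\end{lemma}

\subsection{The limit points are regular Gibbs states}

Let $\xi$ be a limit point. By Skorokhod's theorem we may assume that $\xi_n\to\xi$ almost surely along a subsequence. By (\ref{mom}), the sums $\sum_j\varphi(x_j)$ then converge in probability for every bounded piecewise continuous $\varphi=O(x^{-2})$. Property G1 is already established.

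\smallskip
\emph{Property G2.} Let $x\ge2$. We have
\[
\frac1\pi\int_0^x\Im S_n(t+i)dt=\sum_j\frac{\arctan x_j+\arctan(x-x_j)}{\pi}.
\]
The $j$th term differs from $\mathbf 1_{(0,x]}(x_j)$ by at most $C\min\{(1+r)^{-1},xr^{-2}\}$, where $r$ is the distance from $x_j$ to $\{0,x\}$. By (\ref{mom}) the total error is $O(\log x)$ in $L^p$. In the integral of $S_n-i\pi$ over $[i,x+i]$, deform the path to $i\to ix\to x+ix\to x+i$. By (\ref{loc}) this integral is also $O(\log x)+o(1)$ in $L^p$. Fatou's lemma and translation invariance give the first part of G2. In particular, the real parts have intensity one and $\mathsf s(\{0\})=0$.

Next let $\eta\ge1$ and $\varphi(x)=(x-i\eta)^{-1}-(x-2i\eta)^{-1}$. By (\ref{loc}), $\mathrm{Var}\sum\varphi(x_j)\le C\eta^{-2}$ for the limit process. On one half-line $|\hat\varphi(k)|=2\pi(e^{-\eta|k|}-e^{-2\eta|k|})$, and $\mathsf s$ is even. Hence $\mathsf s\{1/(2\eta)\le|k|\le1/\eta\}\le C\eta^{-2}$. Summation over dyadic scales gives the second part of G2.

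\smallskip
\emph{Property G3.} We first check that the distant particles cancel the force $h$. Write
\[
h+\sum_{|x_k|>M}\frac1{x_k}=\Re S_n(iM)+\sum_k\varphi_M(x_k),\qquad
\varphi_M(x)=\frac{\mathbf 1_{|x|>M}}{x}-\frac{x}{x^2+M^2}.
\]
The function $\varphi_M$ is odd and is $O(|x|^{-3})$. As $n\to\infty$, the last sum tends to $-\int D\,d\varphi_M$, whose $L^1$ norm is $O(M^{-1}\log M)$ by G2. Together with (\ref{loc}) and (\ref{mom}), this shows that
\begin{equation}\label{far}
\Big|h+\sum_{|x_k|>M}\frac1{x_k}\Big|+\sum_{|x_k|>M}\frac{1+y_k^2}{x_k^2}\longrightarrow0
\end{equation}
in probability, when first $n\to\infty$ and then $M\to\infty$.

Label the points of $\xi_n$ in the same way as those of $\xi$. Each labelled point then converges almost surely. Fix $1\le a<b$, a number $B$, and a bounded continuous function $\Phi$ of finitely many labelled points. Let $\mathbf 1_B$ be the indicator of the event that $|y_j|\le B$ for all $a<j<b$. For finite $n$, apart from the negligible event that some of these labels are missing,
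\begin{equation}\label{dlr_n}
\E[\mathbf 1_B\Phi]=\E[\mathbf 1_B\langle\Phi\rangle_{n,B}].
\end{equation}
Here $\langle\cdot\rangle_{n,B}$ averages over the ordered points with labels in $(a,b)$, restricted to the rectangle $[x_a,x_b]\times[-B,B]$, with the weight $e^{-\beta\cH_n}$.

For $\zeta=x+iy$ in a fixed compact set and $|x_k|$ large,
\[
-\log|\zeta-\zeta_k|=-\log|x_k|+x/x_k+O\big((1+y_k^2)/x_k^2\big).
\]
By (\ref{far}), omitting the term $hx$ of (\ref{q_n}) and all points with $|x_k|>M$ changes $\langle\Phi\rangle_{n,B}$ by an amount which tends to zero in probability in the same double limit. The average truncated in this way involves finitely many points and converges almost surely as $n\to\infty$. Hence $\langle\Phi\rangle_{n,B}$ converges in probability to the corresponding average with the weight $e^{-\beta\cH_{a,b}}$. Passing to the limit in (\ref{dlr_n}) and then letting $B\to\infty$, we obtain G3.

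Thus every limit point is a regular Gibbs state for $(\beta,w)$. By Theorem \ref{t:2}, $\xi_n$ converges in distribution, and the limit depends only on $\beta$ and $w$.

\subsection{Convergence of the correlation functions}

We return to the original $V$, for which Lemma \ref{l:1} also holds. Convergence in distribution and (\ref{R_b}) imply that $R_n^{(k)}$ converges weakly. Put $\tilde q_n=q_n-\frac n2V(\lambda_0)-hx$. Since $e^{-hx}=|e^{-h\zeta}|$,
\begin{equation}\label{hol}
R_n^{(k)}(\zeta_1,\dots,\zeta_k)\,e^{\beta\sum_{j\le k}\tilde q_n(\zeta_j)}=\int|\Psi_n(\zeta_1,\dots,\zeta_n)|^\beta\prod_{j>k}d^2\zeta_j,
\end{equation}
where $\Psi_n$ is entire in its first $k$ variables. Let $B_r$ be the ball of radius $r$ in $\C^k$. For an entire $\Psi$ and $\zeta,\zeta'\in B_r$, Cauchy's estimate and the sub-mean value inequality give
\[
\big||\Psi(\zeta)|^\beta-|\Psi(\zeta')|^\beta\big|\le C_r|\zeta-\zeta'|^{\min(1,\beta)}\int_{B_{3r}}|\Psi|^\beta .
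\]
The functions (\ref{hol}) are locally uniformly bounded by (\ref{R_b}) and (\ref{q_n}), so they are equicontinuous on compact sets. Since $\tilde q_n\to w$ locally uniformly, the weak convergence of $R_n^{(k)}$ is in fact locally uniform. \hfill$\square$

\section{Proofs of the auxiliary results}\label{s:3}

\textit{Proof of Lemma \ref{l:1}.}
We combine Thoma's averaging argument for overcrowding \cite{T:24} with a maximum principle, as used for Coulomb gases in \cite{Am:21,T:25}.

Take a real point $\zeta_*$ corresponding to some $\lambda\in\sigma$. Let $B_r$ now be the disc of radius $r$ around $\zeta_*$, and $N_r=\xi_n(B_r)$. By C1 and C2, $\Delta q_n\le A$ in $B_{10\sqrt n}$, with $A$ independent of $n$ and $\zeta_*$.

Let $1\le r\le\sqrt n$ and $\zeta_1,\dots,\zeta_k\in B_r$. Replace these points by independent points $\zeta_j'$, uniform in the discs of radius $9r$ around $\zeta_j$. By subharmonicity, the mean energy of interaction with the other $n-k$ points does not increase. The mean of $q_n(\zeta_j')$ exceeds $q_n(\zeta_j)$ by at most $A(9r)^2/8$. For $j\ne l$ the mean of $\log|\zeta_j'-\zeta_l'|$ is at least $\log(9r)-\frac12\ge\log(2r)+1$. Jensen's inequality therefore gives
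\[
e^{-\beta\cH_n(\zeta_1,\dots,\zeta_n)}\le e^{11\beta Akr^2-\beta\binom k2}\,|B_{9r}|^{-k}\int_{B_{10r}^k}e^{-\beta\cH_n(\zeta_1',\dots,\zeta_k',\zeta_{k+1},\dots,\zeta_n)}\prod_{j\le k}d^2\zeta_j' .
\]
Integrate over $\zeta_1,\dots,\zeta_k\in B_r$ and over those positions of the other points for which fewer than $99k$ of them lie in $B_{10r}$. After multiplication by $\binom nk$ this yields
\[
\PP\{N_r\ge k,\ N_{10r}<100k\}\le e^{11\beta Akr^2-\beta\binom k2}\binom{100k}{k}\le e^{-\beta k^2/4},
\]
provided $k\ge k_0r^2$ with a large constant $k_0$. Apply this with $(r,k)$ replaced by $(10^l,100^lk)$, $l=0,1,\dots$, as long as $100^lk\le n$, and sum. We get $\PP\{N_1\ge k\}\le Ce^{-\beta k^2/4}$ for $k\ge k_0$. Hence all moments of $N_1$ are bounded.

In each variable, $-\cH_n+A|\zeta-\zeta_*|^2/4$ is subharmonic in $B_1$. So $R_n^{(k)}$ at a point corresponding to $\sigma^k$ is at most $C^k$ times its integral over the product of the unit discs around the coordinates. By H\"older's inequality it is at most $C_k$ there.

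Now consider, as a function of $z_1,\dots,z_k$,
\[
\Psi=R_n^{(k)}(\zeta_1,\dots,\zeta_k)\prod_{j\le k}e^{\beta(q_n(\zeta_j)-ng(z_j))}.
\]
In each variable $z$ it is an integral of functions $|Q(z)|^\beta e^{-\beta ng(z)}$, with $Q$ a polynomial of degree $n-1$. Hence it is continuous, is subharmonic outside $\sigma$, and vanishes at infinity. On $\sigma$ we have $q_n-ng=W(\lambda,0)/2$ by (\ref{v}), so $\Psi\le C_k$ on $\sigma^k$. The maximum principle, applied to one variable after another, gives $\Psi\le C_k$ everywhere. Finally, $g(\lambda+i\mu)\le g(\lambda)+\pi|\mu|\max\rho$, and so by C2
\[
\beta\big(ng(z)-q_n(\zeta)\big)\le\tfrac\beta2nv(\lambda)+C|y|-\tfrac\beta2W(\lambda,y/\rho_0)\le\tfrac\beta2nv(\lambda)-|y|+C'.
\]
This proves (\ref{R_b}). \hfill$\square$

\bigskip
\noindent\textit{Proof of Lemma \ref{l:2}.}
We first need the law of large numbers: for every bounded continuous $\varphi$,
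\begin{equation}\label{lln}
n^{-1}\sum_j\varphi(\lambda_j)\to\int\varphi\rho\quad\text{in probability}.
\end{equation}
Apply Jensen's inequality with independent points, where $\lambda_j$ has the density $\rho$ and $\mu_j$ is uniform in $[0,1/n]$. Since $|z_j-z_k|\ge|\lambda_j-\lambda_k|$, we get $\log Z_n\ge\frac\beta2n^2\mathcal E_V[\rho]-O(n\log n)$.

Let $\Omega_n$ be the set of configurations which satisfy (\ref{box}) and for which the two sides of (\ref{lln}) differ by at least a fixed positive number. Every limit of empirical measures of such configurations is a measure on $[-L,L]$ different from $\rho$. Truncating the logarithm from below, and using $W\ge-C$ and the uniqueness of the maximizer, we find $\limsup n^{-2}\sup_{\Omega_n}H<\mathcal E_V[\rho]$. Hence $\PP(\Omega_n)\le e^{-cn^2}$, and (\ref{lln}) follows.

We now estimate the moments of the loop equation, following \cite{BMP:22}. Put $f_j=(x_j-z)^{-1}$, $\eta=\Im z$ and $\Pi=S_n(z)^2+\pi^2$. Since $\Im S_n>0$,
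\begin{equation}\label{stab}
|S_n-i\pi|\le|\Pi|/\pi .
\end{equation}
The identity $f_j-f_k=-(x_j-x_k)f_jf_k$ gives
\begin{align}\label{ward}
2\sum_jf_j\partial_{x_j}\cH_n&=\sum_{j\ne k}f_jf_k(1-\tau_{jk})+2\sum_jf_j\partial_xq_n(\zeta_j)\\
&=\Pi-\sum_jf_j^2-\sum_{j\ne k}f_jf_k\tau_{jk}+r_n,\notag
\end{align}
where
\[
r_n=\frac1{n\rho_0^2}\sum_j\frac{V'(\lambda_j)-V'(\lambda_0)}{\lambda_j-\lambda_0}(1+zf_j)-\pi^2-h^2+\frac1{n\rho_0}\sum_jf_j\,\partial_\lambda W(\lambda_j,y_j/\rho_0).
\]
We have $\sum_{j\neq k}|f_jf_k|\tau_{jk}\le\sum_j|f_j|^2T_j$, and by (\ref{mom})
\begin{equation}\label{f_b}
\Big\|\sum_j|f_j|^2(1+T_j)\Big\|_p\le\frac{C_p}\eta,\qquad\Big\|\sum_j|f_j|^3\Big\|_p\le\frac{C_p}{\eta^2}.
\end{equation}
Lemma \ref{l:1} gives $\|\sum_j(1+y_j^2)^2\|_p\le C_pn$. By the Schwarz inequality, the terms of $r_n$ containing $f_j$ are therefore $O(|z|n^{-1/2})$ in $L^p$. The remaining part of $r_n$ is bounded and tends to zero in probability, by (\ref{lln}) and (\ref{rho}). Thus $\|r_n\|_p\to0$, uniformly for bounded $z$.

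Let $p$ be a positive integer and $\Psi=\Pi^{p-1}\overline\Pi^{\,p}$. Integration by parts in the $x_j$ yields
\[
\beta\,\E\Big[\Psi\sum_jf_j\partial_{x_j}\cH_n\Big]=\E\Big[-\Psi\sum_jf_j^2+\sum_jf_j\partial_{x_j}\Psi\Big].
\]
By (\ref{stab}), $|\partial_{x_j}\Psi|\le C_p|\Pi|^{2p-2}(1+|\Pi|)|f_j|^2$. Insert (\ref{ward}), and use (\ref{f_b}) and H\"older's inequality. For $X=\|\Pi\|_{2p}$ we get
\[
X^{2p}\le\big(C_p\eta^{-1}+o(1)\big)X^{2p-1}+C_p\eta^{-2}X^{2p-2}.
\]
Hence $X\le C_p'\eta^{-1}+o(1)$, and (\ref{stab}) completes the proof. \hfill$\square$

\bigskip
\noindent\textit{Proof of Lemma \ref{l:3}.}
We use two opposite local translations, as in \cite{FP:81,Le:24}. Let $\Phi(\xi)=\exp\{-\sum\varphi(\zeta_j)\}$, where $\varphi\ge0$ is continuous with compact support, and let $t\in\R$. For large $B$ put
\[
\chi(x)=t\min\big\{1,(2-\log|x|/\log B)_+\big\}.
\]
Then $\chi=t$ on $[-B,B]$ and $|\chi'|\le1/2$. A computation in the variable $\log|x|$ gives
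\begin{equation}\label{cap}
\iint\Big(\frac{\chi(x)-\chi(x')}{x-x'}\Big)^2dxdx'+\int\chi'(x)^2dx\le\frac{Ct^2}{\log B}.
\end{equation}
The substitutions $\zeta_j\to\zeta_j\pm\chi(x_j)$ show that $\E\,\Phi(\xi_n\mp t)=\E[\Phi(\xi_n)J_\pm]$, where $J_\pm$ is the ratio of the densities multiplied by the Jacobian. Using $|\zeta+u||\zeta-u|\ge|\zeta|^2-|u|^2$ and $|\partial_x^2q_n|\le C(1+y^2)/n$, we find $(J_+J_-)^{1/2}\ge e^{-CY}$, with
\[
Y=\sum_{j\ne k}\Big(\frac{\chi(x_j)-\chi(x_k)}{x_j-x_k}\Big)^2+\sum_j\chi'(x_j)^2+\frac1n\sum_j\chi(x_j)^2(1+y_j^2).
\]
By (\ref{R_b}) and (\ref{cap}), $\E Y\le Ct^2/\log B+o(1)$. The Schwarz inequality gives
\[
\big(\E\,\Phi(\xi_n+t)\;\E\,\Phi(\xi_n-t)\big)^{1/2}\ge\E\,\Phi(\xi_n)-C\,\E Y .
\]
Let $n\to\infty$ along the subsequence, and then $B\to\infty$. Since $\varphi$ may be replaced by any of its translates, the continuous function $t\mapsto\log\E\,\Phi(\xi+t)$ is convex. It is bounded above, hence constant. \hfill$\square$

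\section{Proof of Theorem \ref{t:2}}\label{s:4}

In this section $\epsilon=1/10$, and probabilities are taken with respect to the measures $\widetilde\PP$ unless stated otherwise. These measures also satisfy G3, because the factor $(x_1-x_0)^{-1}$ does not involve the labels in $(a,b)$. By (\ref{mom}) and Campbell's formula, $y_0$ and $T_0$ are integrable under $\widetilde\PP$. We write $X_m=O_P(c_m)$ if $X_m/c_m$ is tight, and $X_m=o_P(c_m)$ if $X_m/c_m\to0$ in probability.

\subsection{Fluctuations seen from a particle}

We call a label $c$ \emph{$K$-good} if, for all $x$ and $j$,
\begin{equation}\label{good}
|D(x)-D(x_c)|\le K(1+|x-x_c|)^\epsilon,\quad|y_j|\le K(1+|x_j-x_c|)^\epsilon,\quad|x_{c\pm1}-x_c|\ge K^{-1}.
\end{equation}
Introduce the averages
\[
A_x^\pm(r)=\frac1r\int_0^r\big(D(x\pm s)-D(x)\big)ds
\]
and the seminorm
\[
\mathcal B_m[A]=\int_1^m\frac{ds}s\int_0^\infty\frac{\sqrt{s/r}}{s+r}\,|A(r)-A(s)|\,dr+\int_0^\infty\frac{\sqrt{m/r}}{m+r}\,|A(r)|\,dr .
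\]

\begin{lemma}\label{l:4}
For a regular Gibbs state the following statements hold uniformly in the label $c$. The probability that $c$ is $K$-good tends to one as $K\to\infty$. Moreover,
\begin{equation}\label{l4}
x_{c+m}-x_c-m=O_P(\sqrt{\log m}),\qquad\mathcal B_m[A^\pm_{x_c}]=O_P(\log m).
\end{equation}
\end{lemma}

\noindent\textit{Proof.}
All the quantities are functions of the shifted sequence $(\omega_{c+j})$, so we may take $c=0$. Since $\widetilde\PP$ is absolutely continuous with respect to $\PP$, it is enough to argue under $\PP$. The first statement follows from (\ref{as}).

Every spectral measure integrates $(1+k^2)^{-1}$ \cite[Chapter 8]{DVJ}. Thus G2 gives, for $x\ge2$,
\[
\E D(x)^2\le\int\min(x^2,4k^{-2})\,d\mathsf s(k)\le C\log x .
\]
If $x_m>m+s$ then $D(m+s)<-s$, and if $x_m\le m-s$ then $D(m-s)\ge s$. Chebyshev's inequality now proves the first relation in (\ref{l4}).

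For $1\le r\le s\le2r$, the difference $A_0^\pm(r)-A_0^\pm(s)$ is a centred linear statistic. Its test function is continuous and piecewise linear, with Fourier transform bounded by $C\min(r,r^{-1}k^{-2})$. By G2 its variance is bounded. Also $\E|A_0^\pm(r)|\le C$ for $r\le1$. Hence, for $s\ge1$ and $r>0$,
\[
\E|A_0^\pm(r)-A_0^\pm(s)|\le C(1+|\log(r/s)|),\qquad\E|A_0^\pm(r)|\le C\log(2+r),
\]
and $\E\,\mathcal B_m[A_0^\pm]\le C\log m$. Finally, $\sup_r|A^\pm_{x_0}(r)-A_0^\pm(r)|$ is finite almost surely by (\ref{as}), and $\mathcal B_m[A]\le C\log m\,\sup|A|$ for any function $A$. \hfill$\square$

\subsection{Change of variables in a block}

Fix $K$. Let $a\ge1$ and $b=a+m+1$, where $m$ is large. The $m$ points with labels in $(a,b)$ form the \emph{block}, and the other points form the \emph{exterior}. A configuration is \emph{good} if $a$ and $b$ are both $K$-good. In this subsection all constants depend only on $K$ and $\beta$.

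Let $I=(x_a,x_b)$ and $\ell=x_b-x_a$, and for $x\in I$ let $d=d(x)$ be the distance from $x$ to $\partial I$. For a good configuration $\ell=m+O(m^\epsilon)$. We use the Poisson kernel of M.~Riesz for the operator $(-d^2/dx^2)^{1/2}$,
\[
\mathcal P(x,s)=\frac1{\pi|x-s|}\sqrt{\frac{(x-x_a)(x_b-x)}{(s-x_a)(s-x_b)}},\qquad x\in I,\quad s\notin\overline I .
\]
Define $\widehat D=D$ outside $I$, and $\widehat D(x)=\int_{\R\setminus I}\mathcal P(x,s)D(s)ds$ in $I$. The following two facts are classical \cite[Chapter I, \S6]{La:72}, the second being valid for any locally bounded $D$ with $\int|D|(1+s^2)^{-1}ds<\infty$:
\begin{equation}\label{harm}
\int_{\R\setminus I}\mathcal P(x,s)ds=1,\qquad\mathrm{p.v.}\int_\R\frac{\widehat D(s)-\widehat D(x)}{(s-x)^2}ds=0,\qquad x\in I .
\end{equation}

Let $r$ be the distance from $s$ to $I$. Direct differentiation gives
\begin{equation}\label{P_der}
|\partial_x^k\mathcal P|+r|\partial_s\partial_x^k\mathcal P|\le Cd^{-k}\mathcal P,\qquad k\le3 .
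\end{equation}
If $x_a$ is the end of $I$ nearest to $x$, then
\begin{equation}\label{P_b}
\mathcal P(x,x_a-r)\le\frac{\sqrt{d/r}}{d+r},\qquad\mathcal P(x,x_b+r)\le\frac{\sqrt{d/r}}{\ell+r},
\end{equation}
and symmetric bounds hold in the other half of $I$. Let the configuration be good, and let $x_c$ be the end nearest to $x$. Subtracting $D(x_c)$ under the integral and using (\ref{good}), we obtain
\begin{equation}\label{D_hat}
|\widehat D(x)-D(x_c)|\le C(1+d)^\epsilon,\qquad|\widehat D^{(k)}(x)|\le Cd^{\epsilon-k}\quad(d\ge1,\ k=1,2,3).
\end{equation}

Away from $\partial I$, the function $1+\widehat D'$ plays the role of the equilibrium density of the block in the field of the exterior. It need not be positive near $\partial I$, so we correct it there. Define $F:\overline I\to\R$ by
\[
F(x)=x+\widehat D(x)-a\quad\text{for }d(x)\ge\Lambda,\qquad F(x_a)=0,\qquad F(x_b)=m,
\]
and by linear interpolation on the two remaining intervals. Since $x_c+D(x_c)=c$, the bounds (\ref{D_hat}) allow us to fix $\Lambda=\Lambda(K)\ge1$ so that
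\begin{equation}\label{adm}
1/2\le F'\le2
\end{equation}
for every good configuration. Note that $F$ depends only on the exterior.

Whenever $F$ is defined and satisfies (\ref{adm}), we put $G=F^{-1}:[0,m]\to\overline I$ and introduce the \emph{reduced block}
\[
\mathbf t=(t_j,y_{a+j})_{j=1}^m,\qquad t_j=F(x_{a+j}).
\]
It ranges over $\{0<t_1<\dots<t_m<m\}\times\R^m$, a set independent of the exterior. Let $f(\mathbf t\,|\,\xi)$ be its conditional density given the exterior of $\xi$.

Put $\delta(t)=1+\min(t,m-t)$, $\delta_j=\delta(j)$, and
\[
\gamma_j=G(j)-G(j-1)-1,\qquad j=1,\dots,m.
\]
For a good configuration, (\ref{D_hat}) gives
\begin{equation}\label{G_b}
|G'-1|\le C\delta^{\epsilon-1},\qquad|G^{(k)}|\le C\delta^{\epsilon-k}\quad(\delta\ge3\Lambda,\ k=2,3).
\end{equation}
Let $E(t)=\#\{j:t_j\le t\}-t$. We have $E(F(x))=D(x)-\widehat D(x)$ for $d(x)\ge\Lambda$. Hence the reduced block of a good configuration satisfies
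\begin{equation}\label{E_b}
|E(t)|\le C\delta(t)^\epsilon,\qquad|t_j-j|+|y_{a+j}|\le C\delta_j^\epsilon,\qquad\min(t_1,m-t_m)\ge1/C .
\end{equation}
In particular, $\delta(t_j)$ and $\delta_j$ are comparable.

The next lemma computes the weight of the block of one configuration inside the exterior of another. Quantities attached to the second configuration carry a star.

\begin{lemma}\label{l:5}
There are functions $c_1$ and $c_2$ such that, for any two good configurations $\xi$ and $\xi^*$ (possibly equal),
\begin{equation}\label{l5}
\log f(\mathbf t^*|\,\xi)=c_1(\xi)+c_2(\xi^*)-\frac\beta2\sum_{j=1}^m\gamma_jT^*_{a+j}-\beta\sum_{j\in(a,b)}\sum_{k\notin(a,b)}\frac{y_j^*y_k}{(j-k)^2}+O(1).
\end{equation}
\end{lemma}

\noindent\textit{Proof.}
To shorten the formulas we write $t_j$ and $E$ for $t_j^*$ and $E^*$ in this proof. Up to a function of $\xi$, the left side of (\ref{l5}) equals $-\beta\cH_{a,b}+\sum_j\log G'(t_j)$, where $\cH_{a,b}$ is evaluated at the points $G(t_j)+iy^*_{a+j}$. Split the interaction as
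\[
-\log|x+iy|=-\log|x|+\kappa(x,y),\qquad\kappa(x,y)=-\tfrac12\log(1+y^2/x^2).
\]
Accordingly,
\[
\cH_{a,b}=\cH^{\rm line}+\mathcal K^{\rm in}+\mathcal K^{\rm out}+\sum_jw(y^*_{a+j}).
\]
Here $\cH^{\rm line}$ is the logarithmic energy of the real parts, $\mathcal K^{\rm in}$ is the sum of $\kappa$ over the pairs in the block, and $\mathcal K^{\rm out}$ is the sum over the pairs with one point in the exterior. The term with $w$ is absorbed in $c_2$.

\smallskip
\emph{Step 1: the residual potential.}
Let $U_0$ be the potential $U$ of (\ref{H_ab}) with all heights set to zero, and put
\[
\Theta(x)=U_0(x)-\int_I\log|x-s|\,dF(s)-c,
\]
with $c$ chosen so that $\Theta$ vanishes at the middle of $I$. We claim that
\begin{equation}\label{Theta}
|\Theta'(x)|\le Cd^{-2}\quad(d\ge2\Lambda),\qquad|\Theta(x)|\le C\big(1+\log_+(1/d)\big)\quad(x\in I).
\end{equation}

Let $\widetilde D=D$ outside $I$, and $\widetilde D(x)=F(x)+a-x$ in $I$. The unit charges at the real parts of the exterior, together with $dF$, form the measure $d\widetilde D+ds$. Up to a constant, $\Theta$ is its logarithmic potential. For $d(x)>\Lambda$, integration by parts and (\ref{harm}) give
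\[
\Theta'(x)=\mathrm{p.v.}\int\frac{d\widetilde D(s)+ds}{s-x}=\mathrm{p.v.}\int\frac{\widetilde D(s)-\widetilde D(x)}{(s-x)^2}ds=\int\frac{\widetilde D(s)-\widehat D(s)}{(s-x)^2}ds .
\]
The last numerator is bounded and is supported within distance $\Lambda$ of $\partial I$. This proves (\ref{Theta}) for $d\ge2\Lambda$.

Now let $x$ be within distance $2\Lambda$ of an end $x_c$. The charge within distance $3\Lambda$ of $x_c$ consists of a bounded density and boundedly many atoms outside $I$. It contributes $O(1+\log_+(1/d))$ to $\Theta$. The remaining charge contributes $O(1)$ to $\Theta'$, by integration by parts and the bound $|\widetilde D(s)-D(x_c)|\le C(1+|s-x_c|)^\epsilon$. This proves (\ref{Theta}).

\smallskip
\emph{Step 2: the energy of the real parts.}
As in \cite{S:14}, introduce the kernel
\[
L(t,s)=\log\frac{G(t)-G(s)}{t-s},\qquad L(t,t)=\log G'(t).
\]
Let $\nu=dE=\sum\delta_{t_j}-dt$, a measure of total mass zero on $[0,m]$. By the definition of $\Theta$,
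\[
U_0(G(t))=\Theta(G(t))+\int_0^m\big(\log|t-s|+L(t,s)\big)ds+c.
\]
Substituting this in $\cH^{\rm line}$ and completing the square, we obtain the identity
\begin{align}\label{line}
\cH^{\rm line}-\frac1\beta\sum_j\log G'(t_j)={}&-\sum_{j<k}\log|t_j-t_k|+\sum_j\int_0^m\log|t_j-s|\,ds+c'(\xi)\\
&-\frac12\iint L\,d\nu\,d\nu+\int\Big(\Theta\circ G+\Big(\frac12-\frac1\beta\Big)\log G'\Big)d\nu .\notag
\end{align}
The first line on the right is absorbed in $c_1$ and $c_2$. We show that the second line is $O(1)$.

The integral of $\delta^{\epsilon-1}$ over an interval of length $r$ is at most $Cr^\epsilon$. Treating the cases $|t-s|\le\delta(s)/2$ and $|t-s|>\delta(s)/2$ separately, we get from (\ref{G_b})
\begin{equation}\label{L_b}
|L(t,s)|\le C\delta(s)^{\epsilon-1},\qquad|L(t,s)-L(s,s)|\le C|t-s|\,\delta(s)^{\epsilon-2},
\end{equation}
where the second bound requires $\delta(s)\ge6\Lambda$. The derivatives of $L$ are
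\[
\partial_sL=\frac{e^{L(s,s)-L(t,s)}-1}{s-t},\qquad\partial_t\partial_sL=\frac{e^{L(t,t)+L(s,s)-2L(t,s)}-1}{(t-s)^2}.
\]
Consequently,
\begin{align}\label{dL}
|\partial_sL(t,s)|&\le C\delta(s)^{\epsilon-2}&&\text{if }\delta(s)\ge6\Lambda,\\
|\partial_t\partial_sL(t,s)|&\le C\delta(t)^{\epsilon-1}\delta(s)^{-2}&&\text{if }\delta(s)\ge\delta(t)\ge6\Lambda.\notag
\end{align}
For the second bound in the case $|t-s|\le\delta(s)/2$, we differentiate $L=\log\int_0^1G'(t+u(s-t))du$ and use (\ref{G_b}).

Write $\nu=\nu_0+dE_1$, where $E_1=E\,\mathbf 1_{\delta>6\Lambda}$. The measure $\nu_0$ has bounded total variation. It consists of a bounded density and of atoms at distance at least $1/C$ from $0$ and $m$. By (\ref{Theta}) and (\ref{L_b}), the terms of (\ref{line}) containing only $\nu_0$ are $O(1)$. In the other terms we integrate by parts. By (\ref{G_b}), (\ref{E_b}), (\ref{Theta}) and (\ref{dL}), they are bounded by
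\[
C\int_0^m\delta(s)^{2\epsilon-2}ds+C\iint_{\delta(t)\le\delta(s)}\delta(t)^{2\epsilon-1}\delta(s)^{\epsilon-2}dt\,ds=O(1).
\]

\smallskip
\emph{Step 3: pairs inside the block.}
The points $G(t_j)$ are obtained from the points $x^*_{a+j}=G^*(t_j)$ by a deformation:
\begin{equation}\label{Delta}
G(t_j)-G(t_k)=(x^*_{a+j}-x^*_{a+k})e^{\Delta_{jk}},\qquad\Delta_{jk}=(L-L^*)(t_j,t_k)=O(\delta_j^{\epsilon-1}).
\end{equation}
We have $x\partial_x\kappa=y^2/(x^2+y^2)$ and $|(x\partial_x)^2\kappa|\le2x\partial_x\kappa$. Hence $\mathcal K^{\rm in}$ differs from the corresponding sum for $\xi^*$ itself by
\[
\frac12\sum_{j=1}^m\ \sum_{1\le k\le m,\ k\ne j}\tau^*_{a+j,a+k}\big(\Delta_{jk}+O(\Delta_{jk}^2)\big).
\]

For $1\le j\le m$ and any $k\in\mathbb Z$ put $r_{jk}=\min\{1+|x^*_{a+j}-x^*_{a+k}|,\ \delta_j\}$. By (\ref{G_b}) and (\ref{E_b}), $\log G'(t_j)=\gamma_j+O(\delta_j^{2\epsilon-2})$, and the same holds for $G^*$. So (\ref{L_b}) gives, for $1\le k\le m$,
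\[
\Delta_{jk}+O(\Delta_{jk}^2)=\gamma_j-\gamma_j^*+O(\delta_j^{2\epsilon-2}r_{jk}).
\]
For the other $k$ we have $r_{jk}\ge\delta_j/C$, and therefore $\gamma_j-\gamma_j^*=O(\delta_j^{2\epsilon-2}r_{jk})$. Thus we may extend the sum over $k$ to all integers $k\ne j$, with an error of the same form.

By (\ref{good}), a unit interval at distance $r$ from $x^*_{a+j}$ contains at most $C(\delta_j+r)^\epsilon$ real parts of $\xi^*$, and the corresponding heights obey the same bound. Hence by (\ref{T})
\[
\sum_{k\ne j}\tau^*_{a+j,a+k}\,r_{jk}\le C\int_0^\infty\frac{(\delta_j+r)^{3\epsilon}\min(1+r,\delta_j)}{1+r^2}dr\le C\delta_j^{4\epsilon}.
\]
Since $\sum_j\delta_j^{6\epsilon-2}=O(1)$, we conclude that
\[
\mathcal K^{\rm in}=\frac12\sum_{j=1}^m\gamma_jT^*_{a+j}+(\text{a function of }\xi^*)+O(1).
\]

\smallskip
\emph{Step 4: pairs with one point in the exterior.}
Take labels $j\in(a,b)$ and $k\notin(a,b)$, and let $r=|j-k|$. By (\ref{good}), (\ref{G_b}) and (\ref{E_b}), the distance $|G(t_{j-a})-x_k|$ equals $r+O(r^\epsilon)$ and is at least $1/C$. Also $|y_j^*|+|y_k|\le Cr^\epsilon$. The contribution of this pair to $\mathcal K^{\rm out}$ is therefore
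\[
-\frac{(y_j^*-y_k)^2}{2r^2}+O(r^{3\epsilon-3}).
\]
There are at most $2r$ pairs with a given $r$, so the errors add up to $O(1)$. On expanding the square, the terms with $(y_j^*)^2$ and $y_k^2$ are absorbed in $c_2$ and $c_1$. The mixed term gives the last sum in (\ref{l5}). \hfill$\square$

\subsection{The cost of exchanging two blocks}

Let $\PP$ and $\PP^*$ be regular Gibbs states for the same $(\beta,w)$, and let $(\xi,\xi^*)$ have the law $\mathbb P=\widetilde\PP\otimes\widetilde\PP^*$. On the event that both exteriors satisfy (\ref{adm}), let $\mathcal X_a$ be the map which keeps the exteriors and exchanges the reduced blocks $\mathbf t$ and $\mathbf t^*$. It is an involution, it preserves the labelling, and it preserves the Lebesgue measure $d\mathbf t\,d\mathbf t^*$. Hence, for every event $\mathcal A$ in its domain,
\begin{equation}\label{RN}
\mathbb P(\mathcal X_a\mathcal A)=\int_{\mathcal A}J\,d\mathbb P,\qquad J=\frac{f(\mathbf t^*|\,\xi)\,f(\mathbf t\,|\,\xi^*)}{f(\mathbf t\,|\,\xi)\,f(\mathbf t^*|\,\xi^*)}.
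\end{equation}

\begin{lemma}\label{l:6}
For every $\alpha>0$ there are $K$ and $m_0$ such that, for all $m\ge m_0$ and $a\ge1$,
\[
\mathbb P\{\xi\text{ and }\xi^*\text{ are good, and }J\ge m^{-1/2}\}\ge1-\alpha .
\]
\end{lemma}

\noindent\textit{Proof.}
By Lemma \ref{l:4} we can choose $K$ so that both configurations are good with probability at least $1-\alpha/2$. We work on this event. All estimates below are uniform in $a$, by stationarity. Put $u_j=y_j-y_j^*$. The functions $c_1$ and $c_2$ of Lemma \ref{l:5} cancel in $J$, and we get
\begin{equation}\label{J}
\log J=\frac\beta2\sum_{j=1}^m(\gamma_j-\gamma_j^*)(T_{a+j}-T^*_{a+j})+\beta\sum_{j\in(a,b)}\sum_{k\notin(a,b)}\frac{u_ju_k}{(j-k)^2}+O(1).
\end{equation}
We denote by $\langle u\rangle$ and $\langle T\rangle$ the ergodic averages of the sequences $(u_j)$ and $(T_j)$. They may be random, but they are the same in the forward and the backward direction.

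\smallskip
\emph{The dipole term.}
Summation by parts shows that $j\sum_{k\le0}u_k(j-k)^{-2}\to\langle u\rangle$ almost surely as $j\to\infty$. In the same way,
\[
\sum_{j=1}^m\frac{u_j}j=(\langle u\rangle+o(1))\log m,\qquad\sum_{j=1}^m\frac{|u_j|}j=O(\log m).
\]
Hence, almost surely,
\[
\sum_{j=1}^m\sum_{k\le0}\frac{u_ju_k}{(j-k)^2}=\big(\langle u\rangle^2+o(1)\big)\log m .
\]
By stationarity this describes the part $k\le a$ of the double sum in (\ref{J}). The part $k\ge b$ is treated in the same way, with the order of the labels reversed. Since $\langle u\rangle^2\ge0$, the double sum is bounded below by $-o_P(\log m)$.

\smallskip
\emph{The stress term.}
We first show that
\begin{equation}\label{V}
\mathcal V:=\sum_{j=1}^{m-1}\delta_j|\gamma_{j+1}-\gamma_j|=O_P(\log m).
\end{equation}
Since $G''=-(F''/F'^3)\circ G$, we have $\mathcal V\le C+C\int_{d\ge1}d(x)|\widehat D''(x)|dx$. Consider $x=x_a+d$ with $1\le d\le\ell/2$, and write $A^-=A^-_{x_a}$ and $A^+=A^+_{x_b}$. By (\ref{harm}) we may subtract the constant $D(x_a)+A^-(d)$ from $D$ in the formula $\widehat D''(x)=\int\partial_x^2\mathcal P(x,s)D(s)ds$. Integrate by parts once in $s$, and use (\ref{P_der}), (\ref{P_b}) and the identity $D(x_b)-D(x_a)=m+1-\ell$. This gives
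\begin{align*}
d^2|\widehat D''(x)|\le{}&C\int_0^\infty\frac{\sqrt{d/r}}{d+r}|A^-(r)-A^-(d)|\,dr\\
&+C\int_0^\infty\frac{\sqrt{d/r}}{m+r}\big(|A^+(r)|+|A^-(d)|+|m+1-\ell|\big)dr .
\end{align*}
Divide by $d$ and integrate over $1\le d\le\ell/2\le m$. The other half of $I$ is symmetric, so
\[
\mathcal V\le C\big(1+\mathcal B_m[A^-]+\mathcal B_m[A^+]+|\ell-m|\big).
\]
Now (\ref{V}) follows from Lemma \ref{l:4}.

Let $l=\lfloor m/2\rfloor$. For any numbers $v_j$ we have the identity
\begin{equation}\label{abel}
\sum_{j=1}^m(\gamma_j-\gamma_l)v_j=-\sum_{k=1}^{l-1}(\gamma_{k+1}-\gamma_k)\sum_{j=1}^kv_j+\sum_{k=l}^{m-1}(\gamma_{k+1}-\gamma_k)\sum_{j=k+1}^mv_j .
\end{equation}
Taking $v_j=1$ and using $\sum_j\gamma_j=\ell-m$, we get $m|\gamma_l|\le|\ell-m|+\mathcal V$. Next put
\[
e(r)=\sup_{k\ge r}\Big|\frac1k\sum_{j=1}^kT_{a+j}-\langle T\rangle\Big|+\sup_{k\ge r}\Big|\frac1k\sum_{j=1}^kT_{b-j}-\langle T\rangle\Big| .
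\]
By the ergodic theorem, $e(1)=O_P(1)$, and $e(r)\to0$ in probability as $r\to\infty$, uniformly in $a$ and $m$. Apply (\ref{abel}) with $v_j=T_{a+j}-\langle T\rangle$. Each term of the sum $\mathcal V$ is bounded, by (\ref{G_b}). Hence for every $r\le m$
\[
\Big|\sum_{j=1}^m\gamma_jT_{a+j}\Big|\le\big(\langle T\rangle+e(1)\big)|\ell-m|+Cr\,e(1)+2e(r)\mathcal V .
\]
Divide by $\log m$, let $m\to\infty$, and then let $r\to\infty$. By (\ref{l4}) and (\ref{V}), the left side is $o_P(\log m)$. The argument did not use any relation between $\gamma$ and $T$, so it applies to all four products in the first sum of (\ref{J}).

Thus $\log J\ge-o_P(\log m)$, and the lemma follows. \hfill$\square$

\subsection{Summation over the position of the block}

Let $\psi$ be a bounded complex Lipschitz function of $\omega_0,\dots,\omega_q$, and let $\theta\in\R$. Put $\psi_j(\xi)=e^{ij\theta}\psi(\omega_j,\dots,\omega_{j+q})$. Apply the ergodic theorem to the product of the shift and the rotation by $\theta$. It shows that the forward and the backward averages of $\psi_j(\xi)$ converge almost surely to the same limit $\langle\psi\rangle_\theta(\xi)$. This limit is the orthogonal projection of $\psi$ on the eigenspace of the shift with the eigenvalue $e^{-i\theta}$. We claim that
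\begin{equation}\label{claim}
\langle\psi\rangle_\theta(\xi)=\langle\psi\rangle_\theta(\xi^*)\qquad\mathbb P\text{-almost surely}.
\end{equation}

Suppose that this is false. After multiplying $\psi$ by a power of $i$, we can find $c\in\R$ and $\eta,\alpha>0$ such that the event
\begin{equation}\label{sep}
\Re\langle\psi\rangle_\theta(\xi)>c+2\eta,\qquad\Re\langle\psi\rangle_\theta(\xi^*)<c-2\eta
\end{equation}
has probability $3\alpha$. Take $K$ and $m_0$ from Lemma \ref{l:6}. By stationarity there is also $r_0$, independent of $a$, such that with probability at least $1-\alpha$ we have for all $r\ge r_0$
\begin{equation}\label{erg}
\Big|\frac1r\sum_{j=a-r+1}^a\psi_j(\xi)-\langle\psi\rangle_\theta(\xi)\Big|\le\eta,\qquad
\Big|\frac1r\sum_{j=a+1}^{a+r}\psi_j(\xi^*)-\langle\psi\rangle_\theta(\xi^*)\Big|\le\eta .
\end{equation}
For large $m$ and $1\le a\le m/2$, let $\mathcal A_a$ be the intersection of the events (\ref{sep}) and (\ref{erg}) with the event of Lemma \ref{l:6}. Then $\mathbb P(\mathcal A_a)\ge\alpha$, and by (\ref{RN})
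\begin{equation}\label{low}
\mathbb P(\mathcal X_a\mathcal A_a)\ge\alpha m^{-1/2}.
\end{equation}

We now show that $a$ can be recovered from the result of the exchange, up to a bounded error. Let $(\xi,\xi^*)\in\mathcal A_a$, and let $\tilde\xi$ be the first component of $\mathcal X_a(\xi,\xi^*)$. For $j<a-q$ we have $\psi_j(\tilde\xi)=\psi_j(\xi)$. Inside the block the heights of $\tilde\xi$ are those of $\xi^*$, and the gaps are related by (\ref{Delta}). Hence
\[
|\psi_j(\tilde\xi)-\psi_j(\xi^*)|\le C(j-a)^{\epsilon-1},\qquad a<j\le m/2 .
\]
Consider the partial sums
\[
Y(r)=\sum_{j=1}^r\big(\Re\psi_j(\tilde\xi)-c\big),\qquad1\le r\le m/2 .
\]
By (\ref{sep}) and (\ref{erg}),
\[
Y(r)-Y(a)\le-\eta|r-a|+C|r-a|^\epsilon,\qquad|r-a|\ge r_0 .
\]
So the first point at which $Y$ attains its maximum lies within a distance $r_1$ of $a$, where $r_1$ does not depend on $a$ or $m$. This point is a function of $\tilde\xi$ and $m$ only. Therefore each pair of configurations belongs to at most $2r_1+1$ of the events $\mathcal X_a\mathcal A_a$. Summing (\ref{low}) over $a$, we get
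\[
\lfloor m/2\rfloor\,\alpha m^{-1/2}\le2r_1+1,
\]
which is false for large $m$. This proves (\ref{claim}).

Take $\theta=0$ in (\ref{claim}) and integrate. We see that $\psi$ has the same mean under $\widetilde\PP$ and $\widetilde\PP^*$. Since $\psi$ is arbitrary, the sequence $(\omega_j)$ has the same law under both measures, and hence $\PP=\PP^*$.

Finally, $\xi$ and $\xi^*$ are independent, so (\ref{claim}) forces $\langle\psi\rangle_\theta$ to be almost surely constant for every $\theta$. The functions $\psi$ and their shifts are dense in $L^2$. Thus the shift has no nonconstant eigenfunctions, that is, it is weakly mixing. \hfill$\square$

\end{document}
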